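\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\Prob}{\mathbb P}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\sub}{\subseteq}
\newcommand{\geo}{\partial_\infty}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Cdim}{\operatorname{Confdim}}

\begin{document}

\title[Embeddings below the conformal dimension]
{Embeddings of hyperbolic groups below the conformal dimension}
\author{Claude}
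\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a hyperbolic group whose boundary is combinatorially Loewner,
and is a Menger curve or has conformal dimension greater than $2$. Then
every hyperbolic group with one-dimensional boundary of smaller conformal
dimension embeds quasi-isometrically in $G$. This follows from a sharp
theorem on approximating continuous maps by quasi-symmetric embeddings,
which needs no Loewner hypothesis. It also follows that every infinite
hyperbolic group with property (T) contains quasi-isometric copies of all
hyperbolic groups with one-dimensional boundary of conformal dimension at
most $2$.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Menger, every compact metric space of dimension
one embeds in the curve that bears his name. The boundary of a hyperbolic
group is a Menger curve as soon as it is one-dimensional, connected,
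non-planar, and without local cut points \cite{KK}. Topology therefore
cannot decide whether one such group embeds quasi-isometrically in another.
Pansu's conformal dimension \cite{Pan} does give an obstruction: if $H$
embeds in $G$, then
$$\Cdim \geo H\le \Cdim \geo G.$$

The extremal cases of dimension inequalities on the boundary tend to be
rigid. Bonk and Kleiner \cite{BK1} showed that an Ahlfors $n$-regular
boundary of topological dimension $n$ is quasi-symmetric to the round
sphere, and later \cite{BK2} that an Ahlfors regular boundary metric
realizing a conformal dimension greater than $1$ is Loewner. One may ask
whether the opposite behavior occurs when there is room to spare. Does a
strict inequality of conformal dimensions produce an embedding?

The general constructions in the literature restrict either the source or
the target. Every hyperbolic group embeds in a real hyperbolic space of
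large dimension \cite{BS}, and in a product of binary trees \cite{BDS}. For
arbitrary targets, Bonk and Kleiner \cite{BK3} used a theorem of Tukia
\cite{Tuk} to find a hyperbolic plane in every one-ended hyperbolic group,
and Mackay \cite{Mac1} found a Cantor set of quasi-arcs in every connected
boundary without local cut points. Gromov's round trees \cite{Gro} have
been embedded in small cancellation groups and random groups by using their
presentations \cite{Mac2}. For recent work on obstructions see \cite{HM}.

Here we allow an arbitrary one-dimensional source, and a target about which
nothing combinatorial is known. The target is a \emph{self-similar
continuum} $Z$ in the sense of Section~\ref{sec:mod}; the boundary of any
one-ended hyperbolic group is an example. We attach to $Z$ an exponent
$q(Z)$. It is the supremum of the $p$ for which the combinatorial
$p$-modulus of every open tube in $Z$ tends to infinity as the scale tends
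to zero. We say that $Z$ has the \emph{disjoint continua property} if any
two continua in $Z$ can be approximated in the Hausdorff distance by
disjoint continua. The Menger curve has this property (see \cite{Bes}), and
so do manifolds of dimension at least $3$.

\begin{theorem}\label{main}
Let $Z$ be a self-similar continuum with the disjoint continua property.
Let $X$ be a compact metric space of Nagata dimension at most $1$ with
$\Cdim X<q(Z)$. Then every continuous map $X\to Z$ is a uniform limit of
quasi-symmetric embeddings. For each such $Z$, the statement becomes false
if $q(Z)$ is replaced by a larger number.
\end{theorem}

The next result relates $q(Z)$ to familiar invariants. It involves the
combinatorial Loewner property studied by Bourdon and Kleiner \cite{BoK}.
This property holds for all Loewner spaces, among them the boundaries of
thick right-angled Fuchsian buildings and of rank one symmetric spaces of
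dimension at least $3$. It also holds for the standard Menger sponge and
for many boundaries of Coxeter groups. A group has \emph{property $FL^p$}
if all its affine isometric actions on $L^p$-spaces have fixed points.

\begin{theorem}\label{values}
Let $Z$ be a self-similar continuum.
\begin{itemize}
\item[(i)] If $Z$ has the disjoint continua property, then $q(Z)>1$. If
$q(Z)>2$, then $Z$ has the disjoint continua property.
\item[(ii)] We have $q(Z)\le\Cdim Z$, with equality if $Z$ has the
combinatorial Loewner property.
\item[(iii)] If $Z$ is the boundary of a one-ended hyperbolic group with
property $FL^p$, where $1<p<\infty$, then $q(Z)\ge p$.
\end{itemize}
\end{theorem}

For groups these two theorems have the following consequences.

\begin{theorem}\label{groups}
Let $G$ be a one-ended hyperbolic group, and let $H$ be a non-elementary
hyperbolic group whose boundary has topological dimension at most $1$.
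\begin{itemize}
\item[(i)] Suppose that $\geo G$ has the combinatorial Loewner property, and
is a Menger curve or has conformal dimension greater than $2$. If
$\Cdim\geo H\ne\Cdim\geo G$, then $H$ embeds quasi-isometrically in $G$ if
and only if
$$\Cdim\geo H<\Cdim\geo G.$$
\item[(ii)] The group $H$ embeds quasi-isometrically in $G$ if $G$ has
property {\rm (T)} and $\Cdim\geo H\le2$, or if $G$ has property $FL^p$ for
some $p>2$ and $\Cdim\geo H<p$.
\item[(iii)] If $\geo G$ is a Menger curve or a sphere of dimension at least
$3$, there is $\eps>0$, depending only on $G$, such that $H$ embeds
quasi-isometrically in $G$ whenever $\Cdim\geo H<1+\eps$.
\end{itemize}
\end{theorem}

By (i), the groups whose boundaries are combinatorially Loewner Menger
curves are linearly ordered by embeddability, except for ties in conformal
dimension. No metric realizing the conformal dimension is needed. By (ii),
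every infinite hyperbolic group with property (T) contains a
quasi-isometric copy of every non-elementary convex cocompact subgroup of
${\rm PSL}(2,\mathbb C)$ that is not a lattice. By (iii), the hyperbolic
plane of \cite{BK3} can be replaced by a thick Fuchsian building for the
groups considered there, because the conformal dimensions of Bourdon's
buildings \cite{Bou} accumulate at $1$.

Several cases are not decided here. We do not treat equal conformal
dimensions, planar targets, or sources of higher dimension. When
$q(Z)<\Cdim Z$, Theorem~\ref{main} gives the exact threshold for density of
embeddings, but only a lower bound on the threshold for their existence.

Let us sketch the proof of Theorem~\ref{main}. Choose
$\Cdim X<s<p<q(Z)$. We approximate $X$ by a sequence of graphs. Each graph
arises from the previous one by cutting every edge into $M$ pieces,
replacing each piece by at most $V\approx M^{s-1}$ parallel edges, and
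reconnecting these at the cuts in some bounded but arbitrary way. We draw
the graphs in $Z$ one after another, using chains of balls whose radii vary
from place to place. The modulus hypothesis and Menger's theorem on
disjoint paths allow us to replace a chain by $V$ disjoint chains, each
having about $V^{1/(p-1)}$ times as many balls. Since $s<p$, this factor is
much smaller than $M$. The reconnections are made by general position. We
have no useful estimate for their cost, but it does not depend on the
lengths of the chains. So if each edge needs at most $\Lambda$ balls at one
stage, it needs at most $\Lambda/2+{\rm const}$ at the next. The number of
balls per edge stays bounded, and the limit is quasi-symmetric.

Three ideas are borrowed. The passage from balls to continua in
Lemma~\ref{join} adapts an argument of \cite{BK2} and \cite{BoK}. The use
of compactness on separated families of balls in Section~\ref{sec:gp}, and
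the proof that $q(Z)>1$, follow Mackay \cite{Mac1}. Our drawings are a
version, with variable scale, of the thick embeddings of Kolmogorov and
Barzdin; see \cite{GG}.

\medskip\noindent
{\bf Notation.}
Metrics are written $d$. We use $B(z,r)$ and $\bar B(z,r)$ for open and
closed balls, and $\dist_H$ for the Hausdorff distance. A \emph{continuum}
is a nonempty compact connected set. Graphs have no loops or multiple
edges. For $p>1$ we put $p'=p/(p-1)$. The letter $C$ denotes positive
constants that may change from line to line. Unless stated otherwise, they
depend only on $Z$ and $p$.

\section{Self-similar continua and modulus}\label{sec:mod}

By a \emph{self-similar continuum} we mean a metric continuum $Z$ with more
than one point that has the following three properties.

(1) It is doubling: each ball is covered by a bounded number of balls of
half the radius.

(2) It is linearly connected: any two points $x,y$ lie in a continuum of
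diameter at most $Cd(x,y)$.

(3) It is approximately self-similar: for $0<R\le\diam Z$, the spaces
$(B(z,R),d/R)$ are uniformly bi-Lipschitz homeomorphic to open subsets of
$Z$.

The boundary of a one-ended hyperbolic group with a visual metric has these
properties; see \cite{Coo}, \cite[Proposition~4]{BK3}, and
\cite[Section~3]{BoK}, respectively.

Our statements are insensitive to bi-Lipschitz changes of metric. We
replace $d(x,y)$ by the least diameter of a continuum containing $x$ and
$y$, and rescale. So we may assume throughout that \emph{$\diam Z=1$ and
all balls in $Z$ are connected}. A closed ball of radius $R\le1/2$ is then
a continuum of diameter at least $R$.

We use (3) in the following form. There is $L_0$ such that for all $z\in Z$
and $R\le1$ there is an $L_0$-bi-Lipschitz embedding
\begin{equation}\label{chart}
h\colon (B(z,13R),d/R)\to Z
\end{equation}
whose image contains the closed $(1/L_0)$-neighborhood of
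$h(\bar B(z,11R))$. Indeed, take an open bi-Lipschitz embedding of
$B(z,14R)$, using the identity if $14R>1$. The boundary of $h(B(z,13R))$
has distance at least $2/L_0$ from $h(\bar B(z,11R))$, and balls are
connected.

For each $r>0$ fix a maximal $r$-separated set $N_r\sub Z$. A \emph{weight
at scale $r$} is a function $\rho\colon N_r\to[0,\infty)$. For a compact
set $K$ and an arbitrary set $A$ in $Z$ let
$$L_\rho(K)=\sum_{v\in N_r,\ \dist(v,K)\le r}\rho(v),\qquad
\|\rho\|_A=\Big(\sum_{v\in N_r\cap A}\rho(v)^p\Big)^{1/p},$$
and write $\|\rho\|=\|\rho\|_Z$. A weight is \emph{admissible} for a family
$\F$ of continua if $L_\rho(K)\ge1$ for all $K\in\F$. The \emph{modulus}
$\Mod_p(\F,r)$ is the infimum of $\|\rho\|^p$ over the admissible weights
at scale $r$. So if $\F\neq\emptyset$, then for every weight $\rho$ at
scale $r$ there is $K\in\F$ with
$L_\rho(K)\le\Mod_p(\F,r)^{-1/p}\|\rho\|$. By the doubling property, the
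modulus changes by a bounded factor if we change the sets $N_r$, multiply
$r$ by a bounded factor, or make a bi-Lipschitz change of metric. It is
non-increasing in $p$, as admissible weights can be truncated at $1$.

\begin{definition}
Let $U\sub Z$ be open and connected, and let $U_0,U_1\sub U$ be nonempty
open sets. The \emph{tube} $\F(U,U_0,U_1)$ is the family of continua in $U$
that meet both $U_0$ and $U_1$. For $p>1$ we call $Z$
\emph{$p$-conducting} if $\Mod_p(\F,r)\to\infty$ as $r\to0$ for every tube
$\F$. We let $q(Z)$ be the supremum of these $p$, and put $q(Z)=1$ if there
are none.
\end{definition}

In the rest of this section and in Section~\ref{sec:chains} we assume that
$Z$ is $p$-conducting. We strengthen this hypothesis step by step, first
making it uniform in location and scale.

\begin{lemma}\label{local}
For each $\tau\in(0,1)$ there is a bounded function $\eps_\tau$ on $(0,1]$
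with $\eps_\tau(t)\to0$ as $t\to0$ and with the following property. Let
$r\le R\le1$, let $x,y\in\bar B(z,11R)$, and let $\rho$ be a weight at
scale $r$. Then some continuum $K\sub B(z,13R)$ meets $B(x,\tau R)$ and
$B(y,\tau R)$ and satisfies $L_\rho(K)\le\eps_\tau(r/R)\|\rho\|$.
\end{lemma}

\begin{proof}
Take $h$ as in \eqref{chart} and let $a=\tau/(4L_0)$. Let $U$ be the union
of the balls $B(v,a)$, $v\in N_a$, that meet $h(\bar B(z,11R))$. It is
connected and lies in the image of $h$. Among these balls choose $U_0\ni
h(x)$ and $U_1\ni h(y)$. For given $\tau$ only finitely many tubes
$\F=\F(U,U_0,U_1)$ arise.

Let $t=r/R$. For $w\in N_t$ let $\rho'(w)$ be the sum of $\rho(v)$ over the
$v\in N_r$ for which $\bar B(v,r)$ meets $h^{-1}(\bar B(w,t))$. Then
$\|\rho'\|\le C\|\rho\|$, and $L_\rho(h^{-1}(K'))\le L_{\rho'}(K')$ for
$K'\in\F$. We can therefore take $K=h^{-1}(K')$ for a suitable $K'$, and
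$\eps_\tau(t)=C\max_\F\Mod_p(\F,t)^{-1/p}$. This function tends to $0$ by
hypothesis, and it is bounded for $t$ away from $0$ because
$\Mod_p(\F,t)\ge(\#N_t)^{1-p}$.
\end{proof}

A \emph{configuration} is a quadruple $(E,F,z,R)$, where $R\le1$ and $E,F$
are continua of diameter at least $R$ that meet $\bar B(z,10R)$. For
$0<t\le1$ let $\beta(t)$ be the least number with this property: for every
configuration and every weight $\rho$ at scale $tR$, some continuum
$K\sub B(z,14R)$ meets $E$ and $F$ and satisfies
$L_\rho(K)\le\beta(t)\|\rho\|$. Here $\|\rho\|$ may be replaced by
$\|\rho\|_{B(z,15R)}$, since the other values of $\rho$ play no role.

\begin{lemma}\label{join}
We have $\beta(t)\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Define $\tau$ by $(120\tau)^{1/p}=1/4$. The choice $K=\bar B(z,10R)$ shows
that $\beta$ is bounded on $[\tau,1]$.

Let $t<\tau$, and consider a configuration and a weight at scale $tR$. The
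continuum $E$ has points at every distance up to $R/2$ from a given point
of $E\cap\bar B(z,10R)$. So $E\cap\bar B(z,11R)$ contains at least
$1/(60\tau)$ points with mutual distances at least $30\tau R$, and the same
holds for $F$. We can thus pick $x\in E$ and then $y\in F$, both in
$\bar B(z,11R)$, such that $d(x,y)\ge3\tau R$ and
$$\|\rho\|_{B(x,15\tau R)}\le\tfrac14\|\rho\|,\qquad
\|\rho\|_{B(y,15\tau R)}\le\tfrac14\|\rho\|.$$
Let $K_0$ be the continuum given by Lemma~\ref{local}. Its diameter is at
least $\tau R$, so $(E,K_0,x,\tau R)$ and $(K_0,F,y,\tau R)$ are
configurations. Adding to $K_0$ a joining continuum for each of them, we
find that
$$\beta(t)\le\eps_\tau(t)+\tfrac12\beta(t/\tau).$$
Hence $\beta$ is bounded, and its upper limit at $0$ is at most half of
itself.
\end{proof}

We will use the following special configuration. For $R\le1/6$ take
$E=\bar B(z,R)$ and $F=\bar B(y,R)$ with $d(z,y)=3R$. A continuum joining
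them meets $\bar B(z,R)$ and has diameter at least $R$.

\begin{lemma}\label{refine}
Let $K$ be a continuum, let $r\le R\le1/6$, and let $\rho$ be a weight at
scale $r$. There is a continuum $K'$ with $\dist_H(K,K')\le15R$ and
$$L_\rho(K')\le C_0\,\beta(r/R)
\sum_{v\in N_R,\ \dist(v,K)\le R}\|\rho\|_{B(v,15R)},$$
where $C_0$ depends only on $Z$. If $K$ meets two given continua $E$ and
$F$ of diameter at least $R$, we can arrange that $K'$ meets them as well.
\end{lemma}

\begin{proof}
For each $v$ in the sum, the special configuration gives a continuum $K_v$
of diameter at least $R$ that meets $\bar B(v,R)$. Whenever $d(v,v')\le2R$,
join $K_v$ to $K_{v'}$ using the configuration $(K_v,K_{v'},v,R)$. In the
same way join $E$ to some $K_v$ with $\dist(v,E\cap K)\le R$, and likewise
for $F$. Each continuum chosen at $v$ lies in $B(v,14R)$ and contributes at
most $\beta(r/R)\|\rho\|_{B(v,15R)}$ to $L_\rho$, and boundedly many are
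chosen at each $v$. Their union $K'$ is connected because $K$ is.
\end{proof}

Iteration gives a continuum that is short at many scales simultaneously.

\begin{proposition}\label{allscales}
There is $b\in(0,1/2]$ with the following property. Let $(E,F,z,R)$ be a
configuration. For finitely many integers $k$ with $b^k\le2R$, let $\rho_k$
be a weight at scale $b^k$. Then some continuum $K\sub\bar B(z,11R)$ meets
$E$ and $F$ and satisfies
$$\sum_kL_{\rho_k}(K)\le C\Big(\sum_k\|\rho_k\|^p\Big)^{1/p}.$$
\end{proposition}

\begin{proof}
The number $b$ will be chosen below. Let $m$ be the least integer with
$b^m\le R/30$. For $K\sub\bar B(z,11R)$, the scales $k<m$ contribute
boundedly many terms $\rho_k(v)$ to the left side. So we may assume that
$k$ ranges over $m,\dots,n$.

For $v\in N_{b^k}$ let $\tilde\rho_k(v)$ be the sum of $\rho_k$ over
$N_{b^k}\cap\bar B(v,32b^k)$; then $\|\tilde\rho_k\|\le C\|\rho_k\|$. Put
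$\omega_n=\tilde\rho_n$, and for $k<n$ put
$$\omega_k(v)=\tilde\rho_k(v)+C_0\beta(b)\|\omega_{k+1}\|_{B(v,15b^k)}.$$
The balls $B(v,15b^k)$ have bounded overlap, independently of $b$. By
Lemma~\ref{join} we can fix $b$ so that
$\|\omega_k\|\le\|\tilde\rho_k\|+\frac12\|\omega_{k+1}\|$. Then
$\|\omega_m\|\le C\max_k\|\rho_k\|$.

Let $K_m=\bar B(z,10R)$. Obtain $K_{k+1}$ from $K_k$ by Lemma~\ref{refine},
with the scales $b^{k+1}\le b^k$ and the weight $\omega_{k+1}$, so that it
still meets $E$ and $F$. Then
$$L_{\tilde\rho_k}(K_k)+L_{\omega_{k+1}}(K_{k+1})\le L_{\omega_k}(K_k).$$
The continuum $K=K_n$ lies within $30b^k$ of $K_k$. Hence
$K\sub\bar B(z,11R)$ and $L_{\rho_k}(K)\le L_{\tilde\rho_k}(K_k)$. Summing
over $k$ gives
$\sum_kL_{\rho_k}(K)\le L_{\omega_m}(K_m)\le C\|\omega_m\|$.
\end{proof}

\section{Families of disjoint chains}\label{sec:chains}

In this section we turn the modulus estimate into disjoint chains of balls.
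To obtain the sharp exponent we let the size of the balls vary.

A \emph{gauge} is a $1$-Lipschitz function $\de\colon Z\to(0,1]$. Fix
$\ka=10^{-3}$. For each gauge choose a maximal family of disjoint balls of
the form $B(x,\ka\de(x)/3)$. The corresponding closed balls
$D=\bar B(x,\ka\de(x))$ are called \emph{$\de$-cells}. There are finitely
many of them, and they cover $Z$. We write $x_D$ for the center of $D$, and
put $\de(D)=\de(x_D)$ and $\lambda D=\bar B(x_D,\lambda\ka\de(D))$.

A \emph{chain} is a finite sequence of cells in which consecutive cells
intersect. Any two cells that meet a continuum $K$ are joined by a chain of
distinct cells that meet $K$. Let $|K|_\de$ be the number of $\de$-cells
that meet a set $K$. The doubling property shows that
\begin{equation}\label{count}
|K|_\de\ \text{ is bounded in terms of }\ \diam(K)/\inf_K\de .
\end{equation}

We need a standard duality.

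\begin{lemma}\label{minimax}
Let $I$ be a finite set partitioned into blocks $I_\nu$, and let
$\mathcal A$ be a collection of subsets of $I$. Suppose that for each
$\rho\colon I\to[0,\infty)$ there is $A\in\mathcal A$ with
$\sum_{i\in A}\rho(i)\le a\sum_\nu\|\rho\|_{\ell^p(I_\nu)}$. Then there is
a random $A\in\mathcal A$ such that $\phi(i)=\Prob(i\in A)$ satisfies
$\|\phi\|_{\ell^{p'}(I_\nu)}\le a$ for every $\nu$.
\end{lemma}

\begin{proof}
Otherwise a linear functional $\rho$ strictly separates the convex hull of
the indicator functions of the sets in $\mathcal A$ from the closed convex
set
$$\{\phi\in\R^I:\|\phi_+\|_{\ell^{p'}(I_\nu)}\le a\text{ for all }\nu\}.$$
Choose the sign so that $\rho$ is smaller on the latter set. Then
$\rho\ge0$, and its supremum there is $a\sum_\nu\|\rho\|_{\ell^p(I_\nu)}$.
This contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{cables}
For every gauge $\de$ and every integer $V\ge1$ there is a gauge $\de^*$
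with $c_V\de\le\de^*\le\de/100$ such that the following hold.
\begin{itemize}
\item[(i)] For every $\de$-cell $D$ we have $|11D|_{\de^*}\le CV^{p'}$.
\item[(ii)] Let $D_1,\dots,D_N$ be a chain of $\de$-cells. Then there are
$V$ chains of $\de^*$-cells, each having at most $CNV^{1/(p-1)}$ cells,
such that no cell occurs more than once in the whole family. In each chain
the first cell meets $11D_1$, the last cell meets $11D_N$, and all cells
meet $\bigcup_i11D_i$.
\end{itemize}
Here $c_V>0$ depends only on $V$, $Z$ and $p$, and $C$ does not depend on
$V$ or $\de$.
\end{proposition}

\begin{proof}
A \emph{network} is a family of continua $W_D\sub11D$, indexed by the
$\de$-cells, such that $W_D$ meets $W_{D'}$ whenever $D$ meets $D'$. Fix a
large integer $n$. Let $I$ be the set of triples $(D,k,v)$, where $D$ is a
$\de$-cell, $k\le n$, $b^k\le\ka\de(D)$, and $v\in N_{b^k}$. Partition $I$
into blocks $I_D$ according to the first entry. A network \emph{uses}
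$(D,k,v)$ if $\dist(v,W_D)\le b^k$.

Let $\rho\colon I\to[0,\infty)$, and write $R_D=\ka\de(D)$. We apply
Proposition~\ref{allscales} several times for each $D$, always with the
weights $\rho(D,k,\cdot)$. The special configuration gives a continuum
$K_D\sub11D$ of diameter at least $R_D$ that meets $D$. For each cell $D'$
that meets $D$, the configuration $(K_D,K_{D'},x_D,R_D/2)$ gives a
continuum in $11D$ joining $K_D$ to $K_{D'}$. Let $W_D$ be the union of
these boundedly many continua and $K_D$. We obtain a network for which the
sum of $\rho$ over the triples used is at most
$C\sum_D\|\rho\|_{\ell^p(I_D)}$.

By Lemma~\ref{minimax} there is a random network, taking finitely many
values, such that the probability $\phi(D,k,v)$ of using a triple satisfies
\begin{equation}\label{energy}
\sum_{k,v}\phi(D,k,v)^{p'}\le C\quad\text{for every }D .
\end{equation}
Let $W=\bigcup_DW_D$. Define $\de^*(x)$ to be the largest
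$t\in[0,\de(x)/100]$ with
$$\Prob\big(W\cap B(x,t)\ne\emptyset\big)\le\frac1{2V}.$$
This function is $1$-Lipschitz.

Suppose that
\begin{equation}\label{crowded}
k\le n\quad\text{and}\quad\de^*(x)<b^k\le\ka\de(x)/2 .
\end{equation}
Then $W$ meets $B(x,b^k)$ with probability greater than $1/(2V)$. When it
does, the network uses a triple $(D,k,v)\in I$ with
$d(x,x_D)\le12\ka\de(x)$ and $d(x,v)\le2b^k$. For given $x$ and $k$ there
are boundedly many such triples. So one of them is \emph{heavy}, in the
sense that $\phi(D,k,v)\ge1/(C_1V)$ for a fixed constant $C_1$. By
\eqref{energy}, each $D$ occurs in at most $CV^{p'}$ heavy triples.

It follows that, for given $x$, condition \eqref{crowded} holds for at most
$C_2V^{p'}$ integers $k$, where $C_2$ does not depend on $n$. Choose $n$ so
that more than $C_2V^{p'}+1$ integers $k\le n$ satisfy
$b^k\le\ka\min\de/2$. Then $\de^*\ge b^n$ and $\de^*\ge c_V\de$. In
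particular, $\de^*$ is a gauge.

To prove (i), consider a $\de^*$-cell that meets $11D$. Let $x$ be its
center, and define $k$ by $b^{k+1}\le\de^*(x)<b^k$. If $b^k>\ka\de(x)/2$,
the radius of the cell is comparable to that of $D$, and there are
boundedly many such cells. Otherwise \eqref{crowded} holds, and we get a
heavy triple $(D',k,v)$ with $d(x,v)\le2b^k$. There are boundedly many
possibilities for $D'$. Each triple arises from boundedly many cells, since
their radii are comparable to $b^k$. This proves (i).

For (ii), consider the intersection graph of the $\de^*$-cells that meet
$\bigcup_i11D_i$. By (i) it has at most $CNV^{p'}$ vertices. Let $S$ be a
set of vertices that meets every path from a cell meeting $11D_1$ to a cell
meeting $11D_N$. For every network, the continuum $\bigcup_iW_{D_i}$ must
meet a cell in $S$. A given $\de^*$-cell meets $W$ with probability at most
$1/(2V)$, so $\#S\ge2V$. By Menger's theorem there are $2V$ vertex-disjoint
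paths of this kind. Each of the $V$ shortest has at most $CNV^{p'-1}$
vertices, and $p'-1=1/(p-1)$.
\end{proof}

\section{General position}\label{sec:gp}

In the first two lemmas of this section we assume that $Z$ has the disjoint
continua property. No modulus hypothesis is needed.

\begin{lemma}\label{twocontinua}
For each $\eta\in(0,1)$ there is $\theta(\eta)\in(0,1)$ with the following
property. If $R\le1$ and $E,F\sub\bar B(z,R)$ are continua, then there are
continua $E',F'$ with $\dist_H(E,E')\le\eta R$, $\dist_H(F,F')\le\eta R$,
and $\dist(E',F')\ge\theta(\eta)R$.
\end{lemma}

\begin{proof}
The space of pairs of continua in $Z$ is compact, and the disjoint pairs
are dense in it. So finitely many disjoint pairs form an
$(\eta/L_0)$-dense set. Approximate $(h(E),h(F))$ by one of them, where $h$
is as in \eqref{chart}, and pull back by $h$.
\end{proof}

In the next lemma the separation of two vertices depends on their own
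colors only. This allows us to confine the effect of a crowded region.

\begin{lemma}\label{position}
There are numbers $\ka\ge\sigma_1\ge\sigma_2\ge\dots>0$, depending only on
$Z$, with the following property. Let $\de$ be a gauge. Suppose that each
vertex $w$ of a finite graph is given a $\de$-cell $D_w$ and a positive
integer, called its color. Assume that the cells of adjacent vertices
intersect, and that $10D_w\cap10D_{w'}=\emptyset$ for distinct vertices
$w,w'$ of the same color. Then there are continua $K_w\sub2D_w$ such that
$K_w$ meets $K_{w'}$ if $w$ and $w'$ are adjacent, and
$$\dist(K_w,K_{w'})\ge\sigma_k\de(D_w)$$
if $w$ and $w'$ are distinct, non-adjacent, and have colors at most $k$.
\end{lemma}

\begin{proof}
Say that distinct vertices $w,w'$ \emph{touch} if $3D_w$ meets $3D_{w'}$.
In this case $\de(D_w)$ and $\de(D_{w'})$ agree up to a factor $1.01$, and
$2D_{w'}\sub10D_w$. So touching vertices have different colors, and a
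vertex touches at most one vertex of each color. If $w$ and $w'$ do not
touch, then $\dist(2D_w,2D_{w'})\ge\ka\de(D_w)$. Hence only touching pairs
have to be separated.

List the pairs of positive integers $k<l$ in order of increasing $l$. Put
$\eta_1=1/100$ and $\eta_{i+1}=\min\{\eta_i,\theta(\eta_i)\}/1000$. Start
with $K_w=D_w$. In step $i$ we treat all non-adjacent touching pairs
$(w,w')$ whose colors form the $i$th pair on the list. No vertex belongs to
two such pairs, and no neighbor of $w$ or $w'$ belongs to one.

For each such pair, replace $K_w$ and $K_{w'}$ by the continua of
Lemma~\ref{twocontinua}, with $\eta=\eta_i$ and $R=10\ka\de(D_w)$. For each
neighbor $u$ of $w$, add to $K_u$ a closed ball of radius $\eta_iR$
centered at a point where $K_u$ met the old $K_w$. Do the same for the
neighbors of $w'$. The continua of adjacent vertices then intersect again.

In step $i$, each $K_u$ stays within distance $11\eta_i\ka\de(D_u)$ of its
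predecessor. So it remains in $2D_u$ throughout. By the choice of
$\eta_{i+1}$, a pair treated in step $i$ keeps distance at least
$\theta(\eta_i)R/2$ in all later steps. Pairs with colors at most $k$ are
treated within the first $k^2$ steps, so we can take
$\sigma_k=\ka\min_{i\le k^2}\theta(\eta_i)$.
\end{proof}

\medskip\noindent
\emph{Proof of Theorem~\ref{values}}(i).
Suppose that $Z$ has the disjoint continua property. Let $E$ be a continuum
and let $\de\equiv t$ be a constant gauge. Apply Lemma~\ref{position} to
two disjoint copies of the intersection graph of the cells that meet $E$.
Boundedly many colors suffice. We obtain two continua within Hausdorff
distance $3\ka t$ of $E$ and at distance at least $\sigma t$ from each
other, where $\sigma\in(0,\ka]$ depends only on $Z$.

Given a tube $\F$, choose $E\in\F$ and $t_0\le1$ so that all continua
within Hausdorff distance $t_0$ of $E$ belong to $\F$. Split repeatedly,
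using the gauges $t_k=\sigma^kt_0$. After $k$ steps we have $2^k$ members
of $\F$ with mutual distances at least $t_k/2$. For
$t_{k+1}/5\le r<t_k/5$, H\"older's inequality now gives
$\Mod_p(\F,r)\ge2^k(\#N_r)^{1-p}$. Moreover $\#N_r\le C(t_0)A^k$, where $A$
depends only on $Z$. So $Z$ is $p$-conducting whenever $A^{p-1}<2$, and
$q(Z)>1$.

Now suppose instead that $q(Z)>2$, so that $Z$ is $2$-conducting. Let $E,F$
be continua and $0<\eta<1$. If $r$ is small, Lemmas~\ref{join} and
\ref{refine} show that for every weight $\rho$ at scale $r$ there is a
continuum $E'$ with $\dist_H(E,E')\le\eta$ and
$L_\rho(E')\le\frac12\|\rho\|$. By Lemma~\ref{minimax} there is a random
$E'$ within $\eta$ of $E$ for which $\phi_E(v)=\Prob(\dist(v,E')\le r)$ has
norm at most $1/2$ in $\ell^2(N_r)$. Choose $F'$ independently in the same
way. Then $E'$ and $F'$ meet with probability at most
$\sum_v\phi_E(v)\phi_F(v)\le1/4$. \qed

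\section{Layouts of graphs}\label{sec:layouts}

We now turn to the source. An embedding $f\colon X\to Y$ is
\emph{quasi-symmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$
such that $d(x,y)\le t\,d(x,y')$ implies
$d(f(x),f(y))\le\eta(t)\,d(f(x),f(y'))$. The \emph{conformal dimension}
$\Cdim X$ is the infimum of the $s$ for which $X$ is quasi-symmetric to a
space with the property
\begin{equation}\label{assouad}
\text{an $r$-separated set in a ball of radius $R\ge r$ has
$O((R/r)^s)$ points.}
\end{equation}
For uniformly perfect compact spaces, such as boundaries of non-elementary
hyperbolic groups, this is the Ahlfors regular conformal dimension
\cite[Chapter~2]{MT}.

The space $X$ has \emph{Nagata dimension at most $1$} if there is
$c\in(0,1]$ such that for each $r>0$ it can be covered by sets of diameter
at most $r$ so that no set of diameter at most $cr$ meets three of them.
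This property is a quasi-symmetry invariant \cite[Theorem~1.2]{LS}.

In this section $X$ is compact, has Nagata dimension at most $1$, and
satisfies \eqref{assouad} with some $s>1$. Constants may now depend on $X$
and $s$ as well. For each $r$ we fix a cover as above and make it a
partition into nonempty \emph{pieces}. A ball of radius $R\ge r$ meets at
most $C(R/r)^s$ pieces. Let $\Ga(r)$ be the graph whose vertices are the
pieces, two pieces being adjacent if their distance is less than $cr/2$.
Its degree is at most a constant $\Delta$ independent of $r$.

For a graph $\Ga$, let $\Ga^M$ denote the graph obtained by dividing each
edge into $M$ edges.

\begin{lemma}\label{source}
For every $T\ge100/c$ there are positive integers $M\ge T/C$ and
$V\le CT^{s-1}$ with the following property. Let $\Ga=\Ga(r)$ and
$\Ga'=\Ga(r/T)$ for some $r>0$. Then there is a map
$\pi\colon\Ga'\to\Ga^M$, sending vertices to vertices and each edge to an
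edge or a vertex, such that:
\begin{itemize}
\item[(i)] at most $V$ edges are mapped onto any edge, and at most $CT^s$
vertices are mapped to any vertex;
\item[(ii)] if $u\in\Ga$ and $v\in\Ga'$ are the pieces containing a point
$x\in X$, then $\pi$ maps the subgraph spanned by the vertices within
distance $2$ of $v$ into the union of $u$ and the closed edges of $\Ga$ at
$u$.
\end{itemize}
\end{lemma}

\begin{proof}
Give the edges of $\Ga$ length $1$. Define $\Phi\colon X\to\Ga$ by letting
the barycentric coordinates of $\Phi(x)$ be proportional to the numbers
$(cr/4-\dist(x,u))_+$. If $d(x,y)\le cr/4$, all pieces that contribute to
$\Phi(x)$ or $\Phi(y)$ meet $B(x,cr/2)$. There are at most two such pieces.
One of them contains $x$, so if there are two, they are adjacent. Thus
$\Phi$ is well defined, and $\Phi(x)$ and $\Phi(y)$ lie in a common simplex
at distance at most $Cd(x,y)/r$.

Pick a point $x_v$ in each piece $v$ of $\Ga'$. Each edge $vv'$ of $\Ga'$
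determines a segment $[\Phi(x_v),\Phi(x_{v'})]$ of length at most $a=C/T$.
An edge of $\Ga$ contains at most $CT^s$ nondegenerate segments of this
kind. For a suitable integer $V\le CT^{s-1}$, the points of the edge that
lie in at most $V$ of them therefore have measure at least $1/2$. Among
these points choose $M=\lceil1/(4a)\rceil$ interior points, with mutual
distances greater than $a$, that differ from all the $\Phi(x_v)$.

Identify the chosen points with the edges of $\Ga^M$, and the components of
their complement in $\Ga$ with the vertices of $\Ga^M$. Let $\pi(v)$ be the
component containing $\Phi(x_v)$. Each segment contains at most one chosen
point, so $\pi$ is a map of the required kind and (i) holds. If $v'$ is
within distance $2$ of the vertex $v$ in (ii), then
$d(x,x_{v'})\le4r/T<cr/4$. So $\Phi(x_{v'})$ lies in the open star of $u$,
which gives (ii).
\end{proof}

\begin{definition}
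A \emph{layout} of a finite graph in $Z$ consists of a gauge $\de$ and a
continuum $K_u$ for each vertex $u$, subject to two conditions. If $u$ and
$u'$ are adjacent, then $K_u$ meets $K_{u'}$. If they are distinct and not
adjacent, then no ball $B(z,\de(z))$ meets both $K_u$ and $K_{u'}$. The
\emph{size} of the layout is $\max_u|K_u|_\de$.
\end{definition}

For a layout of $\Ga(r)$ and $x\in X$, let $S(x)$ be the union of the
continua $K_u$ over all $u$ equal or adjacent to the piece containing $x$.
The following is the inductive step in the construction of the embedding.

\begin{proposition}\label{step}
Suppose that $Z$ has the disjoint continua property and is $p$-conducting
for some $p>s$. Then there are $T\ge100/c$, $\Lambda_0$, and $c_0>0$ with
the following property. Let $r>0$ and $\Lambda\ge\Lambda_0$, and let
$(\de,K_u)$ be a layout of $\Ga(r)$ of size at most $\Lambda$. Then
$\Ga(r/T)$ has a layout $(\de',K'_v)$ of size at most $\Lambda$ such that
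$c_0\de\le\de'\le\de/100$ and
\begin{equation}\label{nested}
S'(x)\sub\bigcup_{y\in S(x)}\bar B(y,\de(y)/10)\quad\text{for }x\in X.
\end{equation}
\end{proposition}

\begin{proof}
We choose $T$ at the end. Constants $C$ do not depend on $T$, constants
$C_T$ may, and neither depends on $\Lambda$, $r$, or the layout. Let
$\Ga,\Ga',M,V,\pi$ be as in Lemma~\ref{source}. Let $\de^*$ be the gauge
that Proposition~\ref{cables} associates with $\de$ and $V$.

\smallskip\noindent
\emph{Step 1: cutting the edges.}
For each vertex $u$ of $\Ga$ choose a $\de$-cell $D_u$ that meets $K_u$.
For each edge $uu'$ choose a chain of distinct $\de$-cells meeting
$K_u\cup K_{u'}$ that runs from $D_u$ to $D_{u'}$. It has at most
$2\Lambda$ cells. Cut it into $M$ consecutive subchains of at most
$2\Lambda/M+2$ cells, each beginning with the last cell of the previous
one. We allow subchains with a single cell and call them trivial. Now each
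edge of $\Ga^M$ has a subchain, and each vertex $a$ of $\Ga^M$ has a cell
$D_a$.

The second condition in the definition of a layout has two consequences.

(a) For each $y\in Z$, the ball $B(y,\de(y))$ meets at most $\Delta+1$ of
the sets $K_u$. So $B(y,\de(y)/2)$ meets the chains of at most $C$ edges of
$\Ga$, and it meets $D_a$ for at most $CM$ vertices $a$. As the cells in
each chain are distinct, it meets at most $C$ nontrivial subchains.

(b) Let $uu'$ be an edge of $\Ga$. If $y\in K_u\cup K_{u'}$, then
$B(y,\de(y))$ meets $K_{u''}$ only for $u''$ equal or adjacent to $u$ or
$u'$. So the union of all the balls $B(y,\de(y)/2)$ with
$y\in K_u\cup K_{u'}$ meets $D_a$ for at most $CM$ vertices $a$.

\smallskip\noindent
\emph{Step 2: multiplying the edges.}
For each $\de$-cell $D$ fix a $\de^*$-cell $D^\circ$ that meets it. Give
each vertex $v$ of $\Ga'$ the cell $D_{\pi(v)}^\circ$. For each nontrivial
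subchain take the $V$ chains of Proposition~\ref{cables}(ii).

Let $vv'$ be an edge of $\Ga'$, and put $a=\pi(v)$ and $a'=\pi(v')$. If
$D_a=D_{a'}$, we do nothing. Otherwise $aa'$ is an edge of $\Ga^M$ with a
nontrivial subchain, and we give $vv'$ one of the corresponding $V$ chains.
By Lemma~\ref{source}(i), different edges can be given different chains.
Extend the chain at one end to $D_a^\circ$, using at most $CV^{p'}$
$\de^*$-cells that meet $11D_a$, and likewise at the other end. Subdivide
$vv'$ so that its vertices correspond to the cells of the extended chain.

The result is a subdivision $\Ga''$ of $\Ga'$ with a $\de^*$-cell $D^*_w$
for each vertex $w$, such that the cells of adjacent vertices intersect.
Call $w$ \emph{regular} if it comes from one of the unextended chains, and
\emph{singular} otherwise; the vertices of $\Ga'$ count as singular. Each
singular vertex is attached to a vertex $a$ of $\Ga^M$ such that $D_w^*$
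meets $11D_a$, and at most $C_T$ are attached to each $a$. By (a), a given
$\de^*$-cell belongs to at most $C$ regular vertices and at most $C_T$
singular vertices.

\smallskip\noindent
\emph{Step 3: separating.}
Color the vertices of $\Ga''$ greedily, as required in
Lemma~\ref{position}, beginning with the regular ones. The regular vertices
get colors at most $k_1\le C$, and all vertices get colors at most
$k_2\le C_T$. The lemma yields continua $E_w\sub2D^*_w$.

Assign all interior vertices of each subdivided edge to one of its two
ends. For a vertex $v$ of $\Ga'$, let $K'_v$ be the union of $E_v$ and the
continua $E_w$ with $w$ assigned to $v$. Define
$$\de'(z)=\min\Big\{\frac{\de^*(z)}{10},\
\min_{w,w'}\max\{\dist(z,E_w),\dist(z,E_{w'})\}\Big\},$$
where $w,w'$ range over the pairs of distinct non-adjacent vertices of
$\Ga''$. This function is $1$-Lipschitz. If the value $\de'(z)$ is realized
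by a pair with colors at most $k$, then $\de^*(D^*_w)\ge\de^*(z)/2$, and so
$\de'(z)\ge\sigma_k\de^*(z)/4$. Hence $\de'\ge\sigma_{k_2}\de^*/10$
everywhere, and
\begin{equation}\label{goodgauge}
\de'(z)\ge\sigma_{k_1}\de^*(z)/10
\end{equation}
unless $\dist(z,E_w)\le\de^*(z)/10$ for some singular $w$.

Thus $(\de',K'_v)$ is a layout of $\Ga'$, and $c_0\de\le\de'\le\de/100$
with $c_0=c_V\sigma_{k_2}/10$. If $D^*_w$ meets $11D$ for a $\de$-cell $D$,
then $E_w\sub12D$. If $E_w$ is one of the continua that make up $S'(x)$,
Lemma~\ref{source}(ii) shows that we can take $D$ to meet $S(x)$. This
proves \eqref{nested}.

\smallskip\noindent
\emph{Step 4: the size.}
By \eqref{count} we have $|E_w|_{\de'}\le C_T$ for every $w$, and
$|E_w|_{\de'}\le C$ if \eqref{goodgauge} holds on $E_w$.

Consider a subdivided edge of $\Ga'$, lying over an edge $uu'$ of $\Ga$. It
has at most $C_T$ singular vertices and at most
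$C(2\Lambda/M+2)V^{1/(p-1)}$ regular ones. Suppose that a singular vertex
attached to $a$ causes \eqref{goodgauge} to fail on the continuum of one of
these regular vertices. Then $D_a$ meets $B(y,\de(y)/2)$ for some
$y\in K_u\cup K_{u'}$. By (b), there are at most $C_T$ such singular
vertices. Each of them affects at most $C$ regular vertices of our edge,
because these have distinct $\de^*$-cells. It follows that
$$|K'_v|_{\de'}\le C\,\frac{V^{1/(p-1)}}{M}\,\Lambda+C_T
\le C\,T^{(s-1)/(p-1)-1}\Lambda+C_T .$$
Since $s<p$, we can fix $T$ so that the coefficient of $\Lambda$ is at most
$1/2$. Then we take $\Lambda_0=2C_T$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We have shown that $q(Z)>1$. Choose $s>1$ and $p$ with
$\Cdim X<s<p<q(Z)$. After a quasi-symmetric change of metric, $X$ satisfies
the assumptions of Section~\ref{sec:layouts}. Let $g\colon X\to Z$ be
continuous, and let $0<\eps<1$.

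Consider the cells of the constant gauge $\eps$. For each piece $u$ of
$\Ga(r_0)$ choose a cell $D_u$ that meets $g(u)$. If $r_0$ is small, the
cells of adjacent pieces intersect, because $g$ is uniformly continuous and
there are only finitely many cells. Give all vertices different colors and
apply Lemma~\ref{position}. Together with a small constant gauge
$\de_0\le\eps$, the resulting continua form a layout of $\Ga(r_0)$. We may
assume that $S_0(x)\sub B(g(x),\eps/2)$ for all $x$.

Let $\Lambda\ge\Lambda_0$ be a bound for the size of this layout, and put
$r_j=r_0T^{-j}$. Proposition~\ref{step} gives layouts of all the graphs
$\Ga(r_j)$, of size at most $\Lambda$, with gauges satisfying
$c_0\de_j\le\de_{j+1}\le\de_j/100$. From now on constants may depend on
$T$, $\Lambda$, and the first layout. By \eqref{nested} the compact sets
$$\hat S_j(x)=\bigcup_{y\in S_j(x)}\bar B(y,\de_j(y)/4)$$
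decrease with $j$. The continuum $S_j(x)$ meets at most $(\Delta+1)\Lambda$
of the $\de_j$-cells. So any two values of $\de_j$ on $\hat S_j(x)$ are
comparable, and $\diam\hat S_j(x)$ is at most a constant times any of them.
Hence the sets $\hat S_j(x)$ shrink to a point $f(x)$, and
$d(f(x),g(x))<\eps$. Put $a_j(x)=\de_j(f(x))$.

If $d(x,y)<cr_j/2$, the pieces containing $x$ and $y$ are equal or
adjacent. Then $S_j(x)$ meets $S_j(y)$, and $d(f(x),f(y))\le Ca_j(x)$.

If $d(x,y)>6r_j$, these pieces have distance at least $4$ in $\Ga(r_j)$.
The definition of a layout then gives
$d(z,z')\ge\max\{\de_j(z),\de_j(z')\}$ for all $z\in S_j(x)$ and
$z'\in S_j(y)$. It follows that $d(f(x),f(y))\ge a_j(x)/C$.

For $x\ne y$ let $j=j(x,y)$ be the least $j\ge0$ with $d(x,y)>6r_j$. Then
$d(x,y)$ is comparable to $T^{-j}$. If $j\ge2$ we have
$d(x,y)<cr_{j-2}/2$, and if $j\le1$ then $a_j(x)\ge1/C$. In both cases
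$$a_{j(x,y)}(x)/C\le d(f(x),f(y))\le C\,a_{j(x,y)}(x).$$
Since $c_0\le a_{j+1}(x)/a_j(x)\le1/100$, the map $f$ is a quasi-symmetric
embedding. This proves the first assertion.

For the second assertion, let $q(Z)<p<s$. Let $Y$ be an ultrametric Cantor
set with an Ahlfors $(s-1)$-regular probability measure $\nu$, and let
$X=Y\times[0,1]$. This space is Ahlfors $s$-regular and has Nagata
dimension $1$. In particular $\Cdim X\le s$. As $s$ can be taken
arbitrarily close to $q(Z)$, it suffices to show that quasi-symmetric
embeddings are not dense among the continuous maps $X\to Z$.

Suppose they are. Given a tube $\F=\F(U,U_0,U_1)$, choose a path $\gamma$
in $U$ from $U_0$ to $U_1$, and approximate $(y,t)\mapsto\gamma(t)$ by a
quasi-symmetric embedding $f$. We may assume that all the arcs
$K_y=f(\{y\}\times[0,1])$ belong to $\F$. For $v\in N_r$ let $d_v$ be the
diameter of $f^{-1}(\bar B(v,r))$, and let
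$$\phi(v)=\nu\{y:\dist(v,K_y)\le r\}\le Cd_v^{\,s-1}.$$
If $d_v>0$, pick $x_v\in f^{-1}(\bar B(v,r))$. By quasi-symmetry, $f$ maps
$B(x_v,d_v)$ into $B(v,Cr)$. So these balls have bounded overlap, and
$\sum_vd_v^{\,s}\le C$. Since $(s-1)p'>s$ and $\max_vd_v\to0$ as $r\to0$,
we get $\|\phi\|_{\ell^{p'}}\to0$. Every admissible weight satisfies
$1\le\sum_v\rho(v)\phi(v)\le\|\rho\|\,\|\phi\|_{\ell^{p'}}$. Hence
$\Mod_p(\F,r)\to\infty$ for every tube, contrary to $p>q(Z)$. \qed

\section{The Loewner property and actions on $L^p$-spaces}\label{sec:groups}

For disjoint nondegenerate continua $E,F\sub Z$, let $\F(E,F)$ be the
family of continua that meet both, and let
$t(E,F)=\min\{\diam E,\diam F\}/\dist(E,F)$. The space $Z$ has the
\emph{combinatorial Loewner property} if there are $Q>1$ and positive
increasing functions $\psi_1,\psi_2$, with $\psi_2(t)\to0$ as $t\to0$, such
that
$$\psi_1(t(E,F))\le\Mod_Q(\F(E,F),r)\le\psi_2(t(E,F))$$
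whenever $r\le\min\{\diam E,\diam F\}$. The definition in \cite{BoK} uses
curves and dyadic scales. This changes the moduli by bounded factors only,
since any two points of a continuum are joined by a curve in its
$r$-neighborhood.

We use two known facts, which rest on a theorem of Keith--Kleiner and
Carrasco Piaggio; see \cite[Section~3]{BoK} and \cite{Car}. If
$p>\Cdim Z$, then the $p$-modulus of the continua of diameter at least a
given positive number tends to $0$ with the scale. If $Z$ has the
combinatorial Loewner property, then $Q=\Cdim Z$.

\medskip\noindent
\emph{Proof of Theorem~\ref{values}}(ii).
The first fact gives $q(Z)\le\Cdim Z$. Assume that $Z$ has the
combinatorial Loewner property. Let $r\le R\le a/4$ and $a\le1$. Cover
$Z\setminus B(z,a)$ by closed balls of radius $a/2$ centered in it. The
upper bound then shows that the continua that meet $\bar B(z,R)$ and leave
$B(z,a)$ have $Q$-modulus at scale $r$ at most
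\begin{equation}\label{annulus}
C(a)\,\psi_2(8R/a).
\end{equation}

Let $\F=\F(U,U_0,U_1)$ be a tube. We may shrink $U_0$ and $U_1$ so that
their distance is positive. We first check that $\Mod_Q(\F,r)$ is bounded
away from $0$ for small $r$. Choose $K\in\F$ and $a\le1$ so that all
continua within Hausdorff distance $2a$ of $K$ belong to $\F$. In a
configuration $(E,F,z,R)$, the sets $E$ and $F$ have subcontinua of
diameter at least $R/2$ in $\bar B(z,11R)$. For $r\le R/2$, the continua
joining these have $Q$-modulus at least a positive constant independent of
$R$. (If the subcontinua intersect, a single point joins them.) Fix $R$ so
small that, by \eqref{annulus}, those leaving $B(z,a)$ account for at most
half of this constant. Then for each weight $\rho$ some continuum in
$B(z,a)$ joins $E$ to $F$ and has $L_\rho\le C\|\rho\|_{\ell^Q}$. The
construction in the proof of Lemma~\ref{refine}, applied to $K$, now gives
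$K'\in\F$ with $L_\rho(K')\le C\,\#N_R\,\|\rho\|_{\ell^Q}$. This is the
required lower bound.

Let $1<p<Q$, and suppose that there are admissible weights $\rho_i$ for
$\F$ at scales $r_i\to0$ with $\sum\rho_i^p\le A$. Given $\eps>0$, at most
$A\eps^{-p}$ points $v$ have $\rho_i(v)>\eps$. By \eqref{annulus}, the
members of $\F$ that come within $r_i$ of one of these points have
$Q$-modulus tending to $0$. For the other members $\min\{\rho_i,\eps\}$ is
admissible, so their $Q$-modulus is at most $A\eps^{Q-p}$. For small $\eps$
this contradicts the lower bound. Hence $Z$ is $p$-conducting. \qed

\medskip

Now let $G$ be a one-ended hyperbolic group with property $FL^p$, and let
$Z=\geo G$. It is known that in this case $\Cdim Z\ge p$, as a consequence
of \cite{BP}. We need a statement about every tube, and for this we use the
fixed point property in a quantitative form.

The space $Z$ carries an Ahlfors regular measure $\mu$ \cite{Coo}. By
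\cite{Chr} there are $\lambda\in(0,1)$ and nested partitions of $Z$, up to
null sets, into \emph{cubes} of generations $k=0,1,2,\dots$, such that a
cube of generation $k$ has diameter at most $C\lambda^k$ and contains a
ball of radius $\lambda^k/C$. Skipping generations, we may assume that
there is one cube of generation $0$, and that each child of a cube has at
most half its measure. For a cube $a$ let $|a|$ be its generation, and pick
$x_a\in a$. Join each cube to its children, and join cubes of generation
$k$ whose distance is at most $\lambda^k$. This gives a graph $\cH$ of
bounded degree. It is a hyperbolic filling of $Z$, and so it is
quasi-isometric to $G$; see \cite{BP} and \cite{BS}.

For real functions $\gamma$ on the vertices and $\alpha$ on the ordered
pairs of vertices of a graph, put
$$d\gamma(a,a')=\gamma(a')-\gamma(a),\qquad
d\alpha(a,a',a'')=\alpha(a',a'')-\alpha(a,a'')+\alpha(a,a').$$
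Let $\|\cdot\|_{(R)}$ be the $\ell^p$-norm over the tuples of diameter at
most $R$. We consider only functions $\alpha$ with $\|\alpha\|_{(R)}<\infty$
for all $R$.

\begin{lemma}\label{coercive}
There are $R$ and $C$ such that $\|\alpha\|_{(R)}\le C\|d\alpha\|_{(R)}$
for every $\alpha$ on $\cH$ that satisfies, for each cube $a$,
\begin{equation}\label{meanzero}
\sum_{a'\ \text{\rm child of}\ a}\mu(a')\,\alpha(a,a')=0 .
\end{equation}
\end{lemma}

\begin{proof}
We begin on the Cayley graph of a finite presentation of $G$, with a
symmetric generating set and relators of length at most $R_0$, where
$R_0\ge2$. We claim that
\begin{equation}\label{closed}
\inf_{\gamma\in\ell^p}\|\alpha-d\gamma\|_{(1)}\le C\|d\alpha\|_{(R_0)} .
\end{equation}
This is a familiar ultrapower argument. If \eqref{closed} fails, there are
$\alpha_i$ for which the infimum is $1$, $\|\alpha_i\|_{(1)}\le2$, and
$\|d\alpha_i\|_{(R_0)}\to0$. For a generator $e$ define
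$\xi_i(e)\in\ell^p(G)$ by $\xi_i(e)(g)=\alpha_i(g,ge)$. The sum of
$\alpha_i$ around a loop of length at most $R_0$ is a sum of boundedly many
values of $d\alpha_i$. So the $\xi_i$ define a cocycle for the right
regular representation on an ultrapower of $\ell^p(G)$. The ultrapower is
an $L^p$-space \cite{Hr}, and hence the cocycle is a coboundary. This gives
$\gamma_i\in\ell^p(G)$ with $\|\alpha_i-d\gamma_i\|_{(1)}\to0$ along the
ultrafilter, a contradiction.

Summing along geodesics shows that
$\|\alpha\|_{(R)}\le C(R)(\|\alpha\|_{(1)}+\|d\alpha\|_{(R)})$. So for each
$R\ge R_0$, inequality \eqref{closed} holds with $\|\cdot\|_{(R)}$ on both
sides. It then holds on $\cH$ for large $R$ as well. To see this, let
$\iota\colon G\to\cH$ be a quasi-isometry with quasi-inverse $\iota'$, and
write $\bar a=\iota(\iota'(a))$. Apply the inequality on $G$ to the
pull-back of $\alpha$ to get $\gamma_0$, and put
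$\gamma(a)=\gamma_0(\iota'(a))-\alpha(a,\bar a)$. Then
$(\alpha-d\gamma)(a,a')$ equals
$$\alpha(\bar a,\bar a')-d\gamma_0(\iota'(a),\iota'(a'))
+d\alpha(a,a',\bar a')-d\alpha(a,\bar a,\bar a').$$
This gives the bound on $\|\alpha-d\gamma\|_{(1)}$, and we sum along
geodesics once more.

Finally, let $P\gamma(a)$ be the $\mu$-weighted mean of $\gamma$ over the
children of $a$. By Jensen's inequality, $P$ has norm at most $2^{-1/p}$ on
$\ell^p(\cH)$. If \eqref{meanzero} holds, then $(P\gamma-\gamma)(a)$ is the
mean of $(d\gamma-\alpha)(a,\cdot)$ over the children of $a$. Hence
$\|\gamma\|_{\ell^p}\le C\|\alpha-d\gamma\|_{(R)}$ for all
$\gamma\in\ell^p(\cH)$. So $\|\alpha\|_{(R)}\le C\|\alpha-d\gamma\|_{(R)}$,
and the lemma follows.
\end{proof}

Fix this $R$. For a measurable function $f\colon Z\to[0,1]$ let $f_a$ be
its mean on the cube $a$. For a compact set $Y\sub Z$ let $E_k(f,Y)$ be the
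sum of $|f_a-f_{a'}|^p$ over all pairs at distance at most $R$ in $\cH$
with $|a|=k$ and $x_a\in Y$.

\begin{lemma}\label{caccioppoli}
Let $U\sub Z$ be open and $Y\sub U$ compact. There are a compact set
$Y'\sub U$ and constants $C_Y$, $n_Y$ such that for all measurable
$f\colon Z\to[0,1]$ and all $n\ge n_Y$,
$$\sum_{k\le n}E_k(f,Y)\le C_Y\Big(1+\sum_{|k-n|\le R}E_k(f,Y')\Big).$$
\end{lemma}

\begin{proof}
Let $\chi\colon Z\to[0,1]$ be Lipschitz, equal to $1$ on $Y$, and with
support in the interior of a compact set $Y'\sub U$. Fix an integer $m$
with $\sum_a\lambda^{mp|a|}<\infty$. Put $w(a)=\chi(x_a)^m$ if $|a|\le n$,
and $w(a)=0$ otherwise. The function $\alpha(a,a')=w(a)(f_{a'}-f_a)$
satisfies \eqref{meanzero}, and
$$d\alpha(a,a',a'')=(w(a')-w(a))(f_{a''}-f_{a'}).$$
Consider a triple of diameter at most $R$, and let $\eps>0$. If
$|a|,|a'|\le n$, then $|\chi(x_a)-\chi(x_{a'})|\le C(\chi)\lambda^{|a'|}$,
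and so
$$|w(a')-w(a)|\le\eps\,w(a')+C(\eps,\chi)\lambda^{m|a'|}.$$
In the remaining cases $w(a')=w(a)$, unless $|a'|$ is within $R$ of $n$
and, for large $n$, $x_{a'}\in Y'$. Therefore
$$\|d\alpha\|_{(R)}\le C\eps\|\alpha\|_{(R)}+C(\eps,\chi)
+C\Big(\sum_{|k-n|\le R}E_k(f,Y')\Big)^{1/p}.$$
Apply Lemma~\ref{coercive} and absorb the first term by taking $\eps$
small.
\end{proof}

\medskip\noindent
\emph{Proof of Theorem~\ref{values}}(iii).
Suppose that a tube $\F(U,U_0,U_1)$ has admissible weights $\rho_i$ of
bounded norm at scales $r_i\to0$. Say that $f$ has \emph{finite energy} if
$\sum_kE_k(f,Y)<\infty$ for every compact $Y\sub U$. We will construct a
nonconstant indicator function of finite energy, and then show that there
is no such function.

For $x\in U$ let $g_i(x)$ be the minimum of $1$ and the numbers
$L_{\rho_i}(K)$, where $K\sub U$ is a continuum that contains $x$ and meets
$U_0$. Then $g_i=1$ on $U_1$, and $g_i(x)\le L_{\rho_i}(\{x\})$ on $U_0$.
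The oscillation of $g_i$ on a closed ball $B\sub U$ is at most
$L_{\rho_i}(B)$. Choose $n_i$ so that $\lambda^{n_i}$ is comparable to
$r_i$. On a cube $a$ of generation $n_i$, let $f_i=g_i(x_a)$ if $x_a\in U$,
and $f_i=0$ otherwise. For each compact $Y'\sub U$ and large $i$ we get
$$\sum_{|k-n_i|\le R}E_k(f_i,Y')\le C\|\rho_i\|^p .$$
Let $f$ be a weak-$*$ limit in $L^\infty(\mu)$ of a subsequence of $(f_i)$.
By Lemma~\ref{caccioppoli} it has finite energy. It equals $1$ almost
everywhere on $U_1$. It vanishes almost everywhere on $U_0$, because the
sum of $g_i(x_a)^p$ over the cubes of generation $n_i$ with $x_a\in U_0$ is
bounded, while the measures of these cubes tend to $0$.

Let $o_f(a)$ be the mean of $|f-f_a|$ on $a$, and let $u(a)$ be the maximum
of $|f_{a'}-f_a|$ over the children $a'$ of $a$. Martingale convergence
gives $o_f\le\sum_{l\ge0}P^lu$. Since $\|P\|<1$, finite energy implies that
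\begin{equation}\label{oscillation}
\sum_{x_a\in Y}o_f(a)^p<\infty\quad\text{for every compact }Y\sub U .
\end{equation}
If $\zeta\colon[0,1]\to[0,1]$ is Lipschitz, then
$|(\zeta\circ f)_a-\zeta(f_a)|\le\operatorname{Lip}(\zeta)\,o_f(a)$. Hence
$E_k(\zeta\circ f,Y')\to0$ as $k\to\infty$. Lemma~\ref{caccioppoli} now
gives $\sum_kE_k(\zeta\circ f,Y)\le C_Y$, with a bound independent of
$\zeta$. Let $\zeta$ converge pointwise to the indicator function of
$[1/2,1]$. We conclude that the indicator function $g$ of $\{f\ge1/2\}$ has
finite energy.

Thus \eqref{oscillation} holds for $g$, and $o_g(a)=2g_a(1-g_a)$. Fix a
continuum $K$ in the tube. The cubes of generation $k$ whose closures meet
$K$ span a connected subgraph of $\cH$. For large $k$, the numbers $g_a$ on
this subgraph are within $1/4$ of $0$ or $1$, and they change by less than
$1/4$ along each edge. But they take both of the values $0$ and $1$. This
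contradiction shows that $Z$ is $p$-conducting. \qed

\medskip\noindent
\emph{Proof of Theorem~\ref{groups}.}
The Nagata dimension of $\geo H$ equals its topological dimension
\cite{BL}. Since $\geo H$ is uniformly perfect, a quasi-symmetric embedding
$\geo H\to\geo G$ has a distortion function of power type
\cite[Theorem~11.3]{Hei}, and so it extends to a quasi-isometric embedding
$H\to G$ \cite{BS}. Conversely, a quasi-isometric embedding induces a
quasi-symmetric embedding of the boundaries, and this forces
$\Cdim\geo H\le\Cdim\geo G$.

By Theorem~\ref{main} it remains to check in each case that $\geo G$ has
the disjoint continua property and that $\Cdim\geo H<q(\geo G)$. For (i)
this follows from parts (i) and (ii) of Theorem~\ref{values}, and for (iii)
from part (i). For (ii) we use parts (i) and (iii), together with the
theorem of Fisher and Margulis that a group with property (T) has property
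$FL^p$ for some $p>2$ \cite[Theorem~1.3]{BFGM}. \qed

\begin{thebibliography}{99}

\bibitem{BFGM}
{\sc U.~Bader, A.~Furman, T.~Gelander, and N.~Monod}, {\em Property (T) and
rigidity for actions on Banach spaces}, Acta Math., 198 (2007),
pp.~57--105.

\bibitem{Bes}
{\sc M.~Bestvina}, {\em Characterizing $k$-dimensional universal Menger
compacta}, Mem. Amer. Math. Soc., 71 (1988), no.~380.

\bibitem{BK1}
{\sc M.~Bonk and B.~Kleiner}, {\em Rigidity for quasi-M\"obius group
actions}, J. Differential Geom., 61 (2002), pp.~81--106.

\bibitem{BK2}
{\sc M.~Bonk and B.~Kleiner}, {\em Conformal dimension and Gromov hyperbolic
groups with 2-sphere boundary}, Geom. Topol., 9 (2005), pp.~219--246.

\bibitem{BK3}
{\sc M.~Bonk and B.~Kleiner}, {\em Quasi-hyperbolic planes in hyperbolic
groups}, Proc. Amer. Math. Soc., 133 (2005), pp.~2491--2494.

\bibitem{BS}
{\sc M.~Bonk and O.~Schramm}, {\em Embeddings of Gromov hyperbolic spaces},
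Geom. Funct. Anal., 10 (2000), pp.~266--306.

\bibitem{Bou}
{\sc M.~Bourdon}, {\em Immeubles hyperboliques, dimension conforme et
rigidit\'e de Mostow}, Geom. Funct. Anal., 7 (1997), pp.~245--268.

\bibitem{BoK}
{\sc M.~Bourdon and B.~Kleiner}, {\em Combinatorial modulus, the
combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn., 7
(2013), pp.~39--107.

\bibitem{BP}
{\sc M.~Bourdon and H.~Pajot}, {\em Cohomologie $\ell_p$ et espaces de
Besov}, J. Reine Angew. Math., 558 (2003), pp.~85--108.

\bibitem{BDS}
{\sc S.~Buyalo, A.~Dranishnikov, and V.~Schroeder}, {\em Embedding of
hyperbolic groups into products of binary trees}, Invent. Math., 169
(2007), pp.~153--192.

\bibitem{BL}
{\sc S.~Buyalo and N.~Lebedeva}, {\em Dimensions of locally and
asymptotically self-similar spaces}, St. Petersburg Math. J., 19 (2008),
pp.~45--65.

\bibitem{Car}
{\sc M.~Carrasco Piaggio}, {\em On the conformal gauge of a compact metric
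space}, Ann. Sci. \'Ec. Norm. Sup\'er. (4), 46 (2013), pp.~495--548.

\bibitem{Chr}
{\sc M.~Christ}, {\em A $T(b)$ theorem with remarks on analytic capacity and
the Cauchy integral}, Colloq. Math., 60/61 (1990), pp.~601--628.

\bibitem{Coo}
{\sc M.~Coornaert}, {\em Mesures de Patterson-Sullivan sur le bord d'un
espace hyperbolique au sens de Gromov}, Pacific J. Math., 159 (1993),
pp.~241--270.

\bibitem{Gro}
{\sc M.~Gromov}, {\em Asymptotic invariants of infinite groups}, in
Geometric group theory, Vol.~2, Cambridge University Press, Cambridge,
1993.

\bibitem{GG}
{\sc M.~Gromov and L.~Guth}, {\em Generalizations of the Kolmogorov-Barzdin
embedding estimates}, Duke Math. J., 161 (2012), pp.~2549--2603.

\bibitem{Hei}
{\sc J.~Heinonen}, {\em Lectures on analysis on metric spaces}, Springer,
New York, 2001.

\bibitem{Hr}
{\sc S.~Heinrich}, {\em Ultraproducts in Banach space theory}, J. Reine
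Angew. Math., 313 (1980), pp.~72--104.

\bibitem{HM}
{\sc D.~Hume and J.~M. Mackay}, {\em Connecting conformal dimension and
Poincar\'e profiles}, preprint, arXiv:2511.10469.

\bibitem{KK}
{\sc M.~Kapovich and B.~Kleiner}, {\em Hyperbolic groups with
low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. (4), 33 (2000),
pp.~647--669.

\bibitem{LS}
{\sc U.~Lang and T.~Schlichenmaier}, {\em Nagata dimension, quasisymmetric
embeddings, and Lipschitz extensions}, Int. Math. Res. Not., 2005,
pp.~3625--3655.

\bibitem{Mac1}
{\sc J.~M. Mackay}, {\em Spaces and groups with conformal dimension greater
than one}, Duke Math. J., 153 (2010), pp.~211--227.

\bibitem{Mac2}
{\sc J.~M. Mackay}, {\em Conformal dimension via subcomplexes for small
cancellation and random groups}, Math. Ann., 364 (2016), pp.~937--982.

\bibitem{MT}
{\sc J.~M. Mackay and J.~T. Tyson}, {\em Conformal dimension: theory and
application}, American Mathematical Society, Providence, RI, 2010.

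\bibitem{Pan}
{\sc P.~Pansu}, {\em Dimension conforme et sph\`ere \`a l'infini des
vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I
Math., 14 (1989), pp.~177--212.

\bibitem{Tuk}
{\sc P.~Tukia}, {\em Spaces and arcs of bounded turning}, Michigan Math. J.,
43 (1996), pp.~559--584.

\end{thebibliography}

\end{document}
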